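# Unbounded families of surfaces with canonical map of degree 3 or 5, or with a canonical pencil of genus 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct regular surfaces of general type with arbitrarily large geometric genus whose canonical map has degree 3, and others whose canonical map has degree 5. Hence surfaces with non-birational canonical map of odd degree do not have bounded invariants, which answers a question of Mendes Lopes and Pardini. We also construct regular surfaces with arbitrarily large geometric genus whose canonical map is composed with a pencil of curves of genus 4. Hence the bound in Xiao's conjecture on canonical pencils is sharp.

## 1. Introduction

We work over $\mathbb C$. Bauer and Pignatelli [BP] classified the regular surfaces with $p_g=4$ and $K^2=8$ whose canonical map factors through an involution. Behind such classifications lies a general problem, studied systematically since Beauville [B]: in which ways can the canonical map fail to be birational, and which of them persist for arbitrarily large $p_g$? The problem has two parts.

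**The canonical image is a surface.** Let $d$ be the degree of the canonical map. Beauville proved that $d\le 9$ for large $p_g$, and Xiao [X1] proved that $d\le 8$ for $p_g>132$. Families with unbounded $p_g$ are known for $d=1,2,4,6,8$; see [B] and [MP2, §4].

For odd $d>1$ only sporadic examples were known. Mendes Lopes and Pardini asked whether such surfaces have bounded invariants [MP2, §5]. The best results assume that the general canonical curve is smooth. Under that assumption Mendes Lopes, Pardini and Pignatelli [MPP], extending [MP1], proved in 2026 that $p_g\le d+2$ when $d>1$ is odd and the canonical image is ruled by lines. They regard this as evidence for boundedness.

We show that boundedness fails, even for regular surfaces with canonical image ruled by lines.

**Theorem A.**

1. *For every $p\ge4$ there is a minimal surface of general type with $p_g=p$ and $q=0$ whose canonical map has degree $3$ onto a smooth rational normal scroll.*
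2. *There are minimal surfaces of general type with $q=0$ and arbitrarily large $p_g$ whose canonical map has degree $5$ onto a smooth rational normal scroll.*

*There are also such surfaces with arbitrarily large $p_g$ and $(d,q)=(3,1)$, and with $(d,q)=(5,2)$.*

**The canonical image is a curve.** Then the canonical map is composed with a pencil of curves of some genus $g$. Beauville proved that $2\le g\le5$ for large $p_g$. Xiao conjectured that $g\le4$ for large $p_g$. This conjecture is settled in the preprints of X. Chen [C] and Benammar Ammar, Chen and Grieve [BCG], which build on work of Sun: if $g=5$, then $p_g\le52$. To my knowledge, unbounded families were known only for $g=2$ and $g=3$; see [B] and [C, §1]. We supply the missing case.

**Theorem B.** *For every $n\ge7$ with $n\equiv1\pmod 6$ there is a minimal surface of general type with $q=0$ and $p_g=(n^2-1)/2$ whose canonical map is composed with a pencil of curves of genus $4$.*

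Together with the results just quoted, the two theorems give the following.

**Corollary.** *The genera of canonical pencils that occur for arbitrarily large $p_g$ are exactly $2,3,4$. The canonical degrees that occur for arbitrarily large $p_g$ are $1,2,3,4,5,6,8$, and possibly $7$.*

I have not been able to decide the case $d=7$.

**Method and credit.** For Theorem A we take a family of curves of genus $g$ over $\mathbb P^1$ whose Jacobians have a constant part of dimension $g-2$. After a base change of large degree, the canonical system cuts on a fibre only the pencil of differentials orthogonal to the constant part. This mechanism is related to Beauville's generating pairs; see [CPT]. The new point is that this pencil can be forced to have exactly one base point. The canonical degree is then $2g-3$. The base point sweeps out a fixed curve of the canonical system, so there is no conflict with [MPP].

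For $g=3$ we use tangential covers of an elliptic curve, which come from the theory of elliptic solitons [K], [TV]. For $g=4$ we intersect two theta divisors in the Jacobian of a special plane quartic. Such intersections appear in Recillas' construction [R].

Theorem B combines Lattès maps with the curves $y^6=x(x-1)(x-\lambda)$. The Jacobians of these curves are known to have an isotrivial part of dimension 3; see [FM], [M], and compare [P]. These sources motivated the constructions, but the proofs do not depend on them.

The canonical map, $p_g$ and $q$ are birational invariants. It therefore suffices to construct smooth projective surfaces with the stated properties.

## 2. Base change

Let $f\colon X\to\mathbb P^1$ be a fibration of a smooth projective surface, with general fibre $F$ of genus $g\ge2$. Let $t$ be the coordinate on the base. We use two known theorems.

- **Fujita [F].** The bundle $f_*\omega_{X/\mathbb P^1}$ is a sum of line bundles of non-negative degree.
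- **Xiao [X2].** If $f$ is not isotrivial, then $q(X)\le (g+1)/2$.

Since $R^1f_*\omega_X=\omega_{\mathbb P^1}$, the Leray spectral sequence gives $q(X)=h^1(f_*\omega_X)$. Hence
$$f_*\omega_{X/\mathbb P^1}=\mathcal O^{\oplus q(X)}\oplus\mathcal W, \tag{1}$$
where $\mathcal W$ is a sum of line bundles of positive degree. The subbundle $\mathcal W$ is uniquely determined.

The fibre of $\mathcal W$ at $f(F)$ is the image of $H^0(K_X+F)\to H^0(K_F)$, that is, the kernel of $H^0(K_F)\to H^1(K_X)$. The latter map is dual to the restriction $H^1(\mathcal O_X)\to H^1(\mathcal O_F)$. So this fibre is
$$W_F=\Big\{\omega\in H^0(K_F):\ \int_F\omega\wedge\bar\alpha=0\ \text{ for all }\alpha\in H^0(\Omega^1_X)\Big\}.$$

**Proposition 1.** *Suppose that for general $F$ the space $W_F$ has dimension $2$ and defines a map $F\to\mathbb P^1$ of degree $d$. Write $\mathcal W=\mathcal O(a_1)\oplus\mathcal O(a_2)$. Let $t=\pi(s)$ be a rational function of degree $n$, unramified over the critical values of $f$. Let $X_\pi$ be the base change of $X$ by $\pi$.*

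*(a) If $n\ge3$, then $X_\pi$ is of general type, with $q(X_\pi)=q(X)$ and $p_g(X_\pi)=n(a_1+a_2)-2$. Its canonical map has degree $d$ onto a smooth rational normal scroll.*

*(b) Let $\sigma$ be an involution of $X$ that acts as $-1$ on $H^0(\Omega_X^1)$ and satisfies $t\circ\sigma=\varepsilon t$, where $\varepsilon=\pm1$. Assume that $n\ge5$ and $\pi(-s)=\varepsilon\pi(s)$. Let $Y_\pi$ be a resolution of the quotient of $X_\pi$ by $(x,s)\mapsto(\sigma x,-s)$. Then $Y_\pi$ is of general type, with $q(Y_\pi)=0$ and $p_g(Y_\pi)\ge n-2$. Its canonical map has degree $d$ onto a smooth rational normal scroll.*

*Proof.* (a) The surface $X_\pi$ is smooth. By flat base change, the direct image of its canonical sheaf is
$$\mathcal O(-2)^{\oplus q(X)}\oplus\mathcal O(na_1-2)\oplus\mathcal O(na_2-2).$$
This gives $q$ and $p_g$. Let $\theta_j$ be a section of $\mathcal O(na_j-2)$ vanishing only at $s=\infty$. Then $H^0(K_{X_\pi})$ has the basis
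$$s^i\theta_j,\qquad j=1,2,\quad 0\le i\le na_j-2. \tag{2}$$
So the canonical map is $(s,\theta_2/\theta_1)\colon X_\pi\dashrightarrow\mathbb P^1\times\mathbb P^1$, followed by a birational map onto the smooth scroll of type $(na_1-2,\,na_2-2)$. On a general fibre, $\theta_2/\theta_1$ is the map defined by $W_F$. Hence the canonical map is generically finite of degree $d$, and $X_\pi$ is of general type.

(b) The holomorphic forms on $Y_\pi$ are the invariant holomorphic forms on $X_\pi$. By (a), all holomorphic 1-forms on $X_\pi$ come from $X$. Hence $q(Y_\pi)=0$.

We may choose the splitting of $\mathcal W$ to be $\sigma$-invariant. If $a_1\ne a_2$, average a splitting of the Harder–Narasimhan filtration. If $a_1=a_2$, linearize $\mathcal O(a_1)$ and diagonalize the action on $H^0(\mathcal W(-a_1))$.

Each $\theta_j$ is then an eigenform. Let $\theta_j'$ be whichever of $\theta_j$ and $s\theta_j$ is invariant. The invariant 2-forms have a basis
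$$s^{2i}\theta'_j,\qquad j=1,2,\quad 0\le i\le b_j,\qquad\text{where } b_j\ge\lfloor (n-3)/2\rfloor\ge1.$$
Thus $p_g(Y_\pi)=b_1+b_2+2\ge n-2$. The canonical map of $Y_\pi$ is $(s^2,\theta_2'/\theta_1')$, followed by a birational map onto the smooth scroll of type $(b_1,b_2)$. A general fibre of $s^2\colon Y_\pi\to\mathbb P^1$ is a copy of a general $F$, and $\theta_2'/\theta_1'$ has degree $d$ on it. ∎

Functions $\pi$ as in (b) exist. For $\varepsilon=1$ and $n$ even, take a general Möbius transform of $s^n$. For $\varepsilon=-1$ and any $n$, take a general constant multiple of
$$\frac{(1+s)^n-(1-s)^n}{(1+s)^n+(1-s)^n},$$
an odd function of degree $n$ branched only over $\pm1$.

## 3. A pencil of plane quartics

Both parts of Theorem A use the polynomial
$$\Phi(u,v)=3(uv+1)^2-4(u^3+v^3+1).$$
Let $C_c\subset\mathbb P^2$ be the quartic with affine equation $\Phi=c$. It meets the line at infinity $\ell_0$ in the divisor $u^2v^2=0$ and is smooth at both points. So $\ell_0$ is a bitangent.

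Let $\zeta$ be a primitive cube root of unity. The curve $C_c$ has the automorphisms
$$\rho(u,v)=(\zeta u,\zeta^{-1}v)\qquad\text{and}\qquad (u,v)\mapsto(v,u).$$

We have $\Phi_u=6v(uv+1)-12u^2$ and $u\Phi_u-v\Phi_v=12(v^3-u^3)$. Hence, up to the action of $\rho$, a critical point of $\Phi$ has $u=v$ and $u(u-1)^2=0$. The critical values are therefore $\Phi(0,0)=-1$ and $\Phi(1,1)=0$.

So $C_c$ is smooth for $c\ne0,-1$. The only singularity of $C_{-1}$ is a node at the origin. Thus $C_{-1}$ is a singular stable curve, and the pencil is not isotrivial.

For $c\neq0,-1$ put $\Omega=du/\Phi_v$. The divisor of $\Omega$ is cut by $\ell_0$. The forms
$$\Omega,\qquad u\Omega,\qquad v\Omega$$
are a basis of $H^0(K_{C_c})$, with $\rho$-eigenvalues $1,\zeta,\zeta^2$. In particular they are mutually orthogonal for the Hermitian form $i\int\alpha\wedge\bar\beta$.

## 4. Degree three

Let $E$ be the elliptic curve $y^2=4x^3+1$, with origin $O$ at infinity. On $E\times\mathbb P^1$, with coordinate $k$ on the second factor, consider the rational function
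$$t=y+3kx-k^3 .$$
Put $w=k^2-x$, so that $y=t-2k^3+3kw$. The equation of $E$ becomes
$$\Psi:=4w^3-3k^2w^2+6tkw-4tk^3+t^2-1=0. \tag{3}$$
The substitution $t=\tau^3$, $w=\tau^2u$, $k=-\tau v$ turns $\Psi$ into $-t^2\Phi(u,v)-1$. So the general fibre of $t$ is the genus 3 curve $C_{-1/t^2}$.

Let $f\colon X\to\mathbb P^1$ be the relatively minimal fibration defined by $t$. The surface $X$ is birational to $E\times\mathbb P^1$. Hence $p_g(X)=0$, and $H^0(\Omega_X^1)$ is spanned by $dx/y$. By (1), $\mathcal W=\mathcal O(1)^{\oplus2}$.

The automorphism $\rho$ of the fibres is induced by $(x,y,k)\mapsto(\zeta x,y,\zeta^{-1}k)$, which multiplies $dx/y$ by $\zeta$. So $dx/y$ restricts to a nonzero multiple of $u\Omega$, and
$$W_F=\langle\Omega,\ v\Omega\rangle .$$
The map defined by $W_F$ is the function $v$. It has degree 3, because $\Phi-c$ is irreducible and has degree 3 in $u$.

Proposition 1(a) now gives surfaces with $q=1$, $p_g=2n-2$ and canonical degree 3, for all $n\ge3$. They are birational to
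$$\big(\pi(s)+k^3-3kx\big)^2=4x^3+1 .$$

The involution $\sigma(x,y,k)=(x,-y,-k)$ changes the signs of $t$ and $dx/y$. It is biregular on $X$, by uniqueness of the relatively minimal model. Proposition 1(b) gives a regular surface $Y_\pi$ with canonical degree 3 for every $n\ge5$. It remains to show that $p_g(Y_\pi)=n-1$.

Consider the closure of (3) in $\mathbb P^2\times\mathbb A^1_t$:
$$4w^3z-3k^2w^2+6tkwz^2-4tk^3z+(t^2-1)z^4=0.$$
Its open part $z\neq0$ is $(E\setminus O)\times\mathbb A^1$, which is smooth. On $z=0$ we have $kw=0$, and the derivative with respect to $z$ is $4(w^3-tk^3)$. So the only singular point is $t=w=z=0$. It is an ordinary double point, with tangent cone $3w^2+4tz=0$.

By adjunction, $f_*\omega_{X/\mathbb P^1}$ is therefore free over $\mathbb A^1_t$ with basis $\Omega',k\Omega',w\Omega'$, where $\Omega'=dk/\Psi_w$.

Split $\mathcal W$ into its two $\rho$-eigenbundles. This splitting is $\sigma$-invariant, since $\sigma$ commutes with $\rho$. Both summands have degree 1, and over $\mathbb A^1_t$ they are generated by $\Omega'$ and $k\Omega'$. So in (2) we may take $\theta_2=k\theta_1$.

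The basis (2) is then $s^ik^j\theta_1$, with $0\le i\le n-2$ and $j=0,1$. For each $i$, exactly one of the two forms is invariant. Hence $p_g(Y_\pi)=n-1$, which proves Theorem A for degree 3. ∎

## 5. Degree five

### 5.1. A genus 4 curve attached to two bitangents

Let $C$ be a smooth plane quartic. We identify $H^0(K_C)$ with the linear forms on $\mathbb P^2$, and also with the invariant 1-forms on $J=\operatorname{Pic}^0(C)$. For an effective divisor $D$ of degree 2, let $\ell_D$ be the line whose intersection divisor with $C$ contains $D$. We use the same symbol for a line and for its equation.

Fix distinct bitangents $\ell_0,\ell_1$, cutting divisors $2D_0,2D_1$. Put
$$\eta=[D_1-D_0]\in J[2]\setminus\{0\},\qquad \Theta=\{[D-D_0]: D\in C^{(2)}\}\subset J .$$

We use the following classical facts; see [ACGH] and [D, Chapters 5 and 6].

- The divisor $\Theta\cong C^{(2)}$ is smooth, ample and symmetric. Its tangent plane at $[D-D_0]$ is the kernel of $\ell_D$.
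- We have $\Theta^3=6$ and $\Theta^2=2[C]$ in cohomology (Poincaré's formula).
- Exactly six unordered pairs of bitangents $\{\ell_D,\ell_{D'}\}$, cutting $2D$ and $2D'$, satisfy $[D'-D]=\eta$. They form the *Steiner complex* of $\eta$. One of them is $\{\ell_0,\ell_1\}$.

Consider two conditions on $(C,\ell_0,\ell_1)$.

**(I)** No effective divisor $D$ satisfies $2D\sim K_C+\eta$.

**(II)** For each of the other five pairs in the Steiner complex, the point $\ell_D\cap\ell_{D'}$ is not on $\ell_0$.

**Lemma 2.** *Assume (I) and (II). Put $\tilde F=\Theta\cap(\Theta+\eta)$ and $F=\tilde F/\langle\eta\rangle$.*

1. *$F$ is a smooth connected curve of genus $4$.*
2. *Multiplication by $-1$ induces an involution $\iota$ of $F$. The $\iota$-invariant holomorphic 1-forms are the multiples of one form $\omega_0\neq 0$.*
3. *Restriction from $J$ defines an isometry $\alpha\mapsto\alpha_F$ from $H^0(K_C)$ onto $\omega_0^\perp\subset H^0(K_F)$.*
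4. *The pencil $\langle\omega_0,(\ell_0)_F\rangle$ defines a map $F\to\mathbb P^1$ of degree $5$.*

*Proof.* A point of $\tilde F$ corresponds to a pair $D,D'\in C^{(2)}$ with $D'\sim D+\eta$. The divisors $D$ and $D'$ have no common point. Otherwise $\eta=[p-q]$ with $p\ne q$, so $2p\sim2q$ and $C$ would be hyperelliptic.

If $\ell_D=\ell_{D'}$, it follows that $D+D'\sim K_C$. Then $2D\sim K_C+\eta$, contrary to (I). So the two theta divisors meet transversally, and the conormal space of $\tilde F$ at this point is $\langle\ell_D,\ell_{D'}\rangle$.

The curve $\tilde F$ is connected, being an ample divisor on $\Theta$. By adjunction, $2g(\tilde F)-2=2\Theta^3=12$. Translation by $\eta$ acts freely, so $g(F)=4$. This proves 1.

A point $e=[D-D_0]\in\tilde F$ gives a fixed point of $\iota$ exactly when $2e\in\{0,\eta\}$. Since $2e=[2D-K_C]$, condition (I) excludes $2e=\eta$. So the fixed points correspond to the six pairs of the Steiner complex. By Hurwitz's formula, $F/\iota$ has genus 1. This proves 2. It also shows that the divisor of $\omega_0$ is the sum of the six distinct fixed points.

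The forms $\alpha_F$ are anti-invariant under $\iota$, hence orthogonal to $\omega_0$. Poincaré's formula gives
$$\int_F\alpha_F\wedge\overline{\beta_F}=\frac12\int_{\tilde F}\alpha\wedge\bar\beta=\int_C\alpha\wedge\bar\beta .$$
Comparing dimensions proves 3.

The form $(\ell_0)_F$ vanishes at the fixed point $\{\ell_D,\ell_{D'}\}$ exactly when $\ell_0\in\langle\ell_D,\ell_{D'}\rangle$. This means that the line $\ell_0$ passes through $\ell_D\cap\ell_{D'}$. That holds for the pair $\{\ell_0,\ell_1\}$ and, by (II), for no other pair. So the base divisor of the pencil is one reduced point, and the degree of the map is $6-1=5$. ∎

### 5.2. A family over the projective line

We return to the quartics of §3. Take a new parameter $t$, and set
$$r=\frac{1-t^3}{3t},\qquad c=4r^3 .$$
Put $T=t^3$, $x=3tu$ and $y=3t^2v$. Then
$$27T^2(\Phi-c)=(xy+9T)^2-4(Tx^3+y^3+27T^2)-4T(1-T)^3. \tag{4}$$
On the line
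$$\ell_1:\quad x+y+2T+1=0,$$
the right side of (4) equals
$$x^4+6x^3+(2m+9)x^2+6mx+m^2=(x^2+3x+m)^2,\qquad m=2T^2+5T+2 .$$
So $\ell_1$ is a bitangent of $C_c$ defined over $\mathbb C(t)$. As before, $\ell_0$ is the line at infinity.

**Lemma 3.** *For general $t$, the triple $(C_c,\ell_0,\ell_1)$ satisfies (I) and (II).*

*Proof.* Work over the open set of the $t$-line where $t\ne0$ and $c\ne0,-1$. Condition (I) says that the finite étale scheme $\{e\in J:2e=\eta\}$ does not meet $\Theta$. Condition (II) says that finitely many determinants of triples of bitangents are nonzero. Both conditions are Zariski open, so it suffices to check one value of $t$.

Take $t=-1$. Then $c=-32/27$, so the quartic $C=C_c$ is smooth. By (4), its homogeneous equation is
$$x^2y^2+4(x^3-y^3)z-18xyz^2+5z^4=Q^2+4P_1P_2=0,$$
where
$$P_1=\ell_0\ell_1=z(x+y-z),\qquad P_2=x^2-(y+z)^2,\qquad Q=xy-2xz+2yz-z^2 .$$

Let $s_1\in H^0(K_C+\eta)$ have divisor $D_0+D_1$. Identify $2(K_C+\eta)$ with $2K_C$ so that $s_1^2=P_1$. The rational section $s_2=Q/(2s_1)$ satisfies $s_2^2=-P_2$, so it is regular. Since $h^0(K_C+\eta)=2$, the sections $s_1,s_2$ form a basis.

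Consequently every product of two sections of $K_C+\eta$ lies in the net $\langle P_1,Q,P_2\rangle$. The square of a section is a multiple of $P_1$ or of
$$G_w:=P_2+wQ-w^2P_1=-(s_2-ws_1)^2\qquad\text{for some }w\in\mathbb C .$$

*Condition (I).* Suppose that $2D\sim K_C+\eta$, and let $\ell_D$ cut $D+D'$. Then also $2D'\sim K_C+\eta$. So $\ell_D^2$ is a product of two sections of $K_C+\eta$, and lies in the net. A member of the net has the form
$$aP_2+bQ+eP_1=a(x^2-y^2)+bxy+(e-2b)xz+(e+2b-2a)yz-(a+b+e)z^2 .$$
Suppose that this is a nonzero square. If $a=0$, it must be a multiple of $z^2$. This forces $b=e=0$, a contradiction.

So we may assume that $a=1$ and that the square is $(x+iy+\gamma z)^2$, where $i$ is one of the square roots of $-1$. The coefficients of $xy$, $xz$ and $yz$ give
$$b=2i,\qquad 2\gamma=e-4i,\qquad 2i\gamma=e+4i-2 .$$
Hence $\gamma=(5-3i)/2$ and $e=5+i$. The coefficient of $z^2$ then requires $4-\tfrac{15}{2}i=-6-3i$, which is false.

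*Condition (II).* For a pair in the Steiner complex we have $D+D'\sim K_C+\eta$, so $\ell_D\ell_{D'}$ is the square of a section. If the pair is not $\{\ell_0,\ell_1\}$, then $\ell_D\ell_{D'}$ is proportional to some $G_w$. It suffices to show that no conic $G_w$ is singular at a point of $z=0$.

At $(x:y:0)$ the partial derivatives of $G_w$ are
$$2x+wy,\qquad wx-2y,\qquad -2y+2w(y-x)-w^2(x+y).$$
The first two vanish only if $w^2=-4$ and $(x:y)=(2:w)$. At $(x,y)=(2,w)$ the third then equals $-2w\ne0$. ∎

### 5.3. The constant part

Expanding both sides verifies the identity
$$3(1+2u+2v+uv)^2=4(1+u+v)^3+\Phi(u,v).$$
It gives a nonconstant morphism to an elliptic curve:
$$h\colon C_c\to E_c=\{3B^2=4A^3+c\},\qquad (A,B)=(1+u+v,\ 1+2u+2v+uv).$$
Put $\alpha=h^*(dA/B)\neq0$.

For a general point $(u,v)\in C_c$, its images under $h,h\rho,h\rho^2$ are three distinct points on the line $B=2A+uv-1$. So $h+h\rho+h\rho^2=0$, and the $\rho$-invariant component of $\alpha$ vanishes. Thus $\alpha$ lies in
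$$U:=\langle u\Omega,\ v\Omega\rangle .$$
The form $\alpha$ is also invariant under $(u,v)\mapsto(v,u)$, which exchanges the lines $\mathbb C\,u\Omega$ and $\mathbb C\,v\Omega$. So both components of $\alpha$ are nonzero. It follows that $\alpha$ and $\rho^*\alpha$ span $U$.

Now let $L=\mathbb C(t)$ and $c=4r^3$. The objects $C_c$, $D_0$, $D_1$, $J$, $\Theta$ and $\eta$ are defined over $L$. By Lemmas 2 and 3, we obtain a smooth genus 4 curve $F\subset J/\langle\eta\rangle$ over $L$, with an involution $\iota$.

The homomorphisms $2h_*$ and $2(h\rho)_*$ from $J$ to $E_c$ kill $\eta$. They therefore give a morphism
$$\psi\colon F\to E_c\times E_c,\qquad \psi\circ\iota=-\psi .$$
The invariant 1-forms pull back under $\psi$ to $U_F=\{\beta_F:\beta\in U\}$.

Let $L'=L(\sqrt r)$, a quadratic extension of $L$. The substitution $A=rA'$, $B=r\sqrt r\,B'$ identifies $E_c$ over $L'$ with the constant curve
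$$E':\quad 3B'^2=4A'^3+4 .$$
The Galois conjugate of this isomorphism is its negative. So the resulting morphism $\psi'\colon F_{L'}\to (E'\times E')_{L'}$ has Galois conjugate $-\psi'=\psi'\circ\iota$.

Let $F'$ be the quadratic twist of $F$ by $\iota$ and $L'/L$. In other words, $F'$ is the quotient of $F_{L'}$ by the composite of $\iota$ and Galois conjugation. Then $\psi'$ descends to a morphism $F'\to(E'\times E')_L$, and $\iota$ descends to $F'$.

Let $f\colon X\to\mathbb P^1$ be the relatively minimal fibration with generic fibre $F'$. Its general fibre is isomorphic to the curve of Lemma 2, which we again call $F$. The descended map is a rational map from $X$ to $E'\times E'$, hence a morphism. It provides two holomorphic 1-forms on $X$ whose restrictions to a general fibre span $U_F$. In particular $q(X)\ge2$.

The fibration $f$ is not isotrivial. Indeed, by Lemma 2(3) the map $J(F)\to J(C_c)/\langle\eta\rangle$ is surjective, so $J(C_c)$ is a quotient of $J(F)$. A fixed abelian variety has only countably many quotients, and each carries only countably many principal polarizations. But by §3 and Torelli's theorem, the polarized Jacobians $J(C_c)$ fall into uncountably many isomorphism classes.

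Xiao's inequality now gives $q(X)\le5/2$, so $q(X)=2$. By Lemma 2(3) and the orthogonality in §3,
$$W_F=U_F^\perp=\langle\omega_0,\ \Omega_F\rangle .$$
The form $\Omega$ corresponds to the line $\ell_0$. By Lemma 2(4), $W_F$ defines a map of degree 5.

Proposition 1(a) gives surfaces with canonical degree 5, $q=2$ and unbounded $p_g$.

Finally, $\iota$ induces an involution $\sigma$ of $X$ that preserves each fibre and acts as $-1$ on $H^0(\Omega_X^1)$. Proposition 1(b), with $\varepsilon=1$ and $n\geq 6$ even, gives surfaces with canonical degree 5, $q=0$ and $p_g\ge n-2$. This completes the proof of Theorem A. ∎

## 6. Canonical pencils of genus four

Fix $n\ge7$ with $n\equiv1\pmod6$, and write $N=n^2=6l+1$.

### 6.1. The surfaces

Let $E$ again be the curve $y^2=4x^3+1$. The function $\lambda_0=(1+y)/2$ satisfies $\lambda_0(\lambda_0-1)=x^3$. It is the quotient map for the automorphism $x\mapsto\zeta x$. It is totally ramified over $0,1,\infty$, at three 3-torsion points of $E$.

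Multiplication by $n$ is étale, commutes with this automorphism, and fixes those three points. It therefore descends to a rational function $\lambda(t)$ of degree $N$, a Lattès map, with
$$\lambda\circ\lambda_0=\lambda_0\circ[n].$$
Comparing ramification indices shows that $\lambda$ fixes $0,1,\infty$ and is unramified at these points. It also shows that every other preimage of $0,1,\infty$ has ramification index 3. Thus
$$\lambda=\frac{tP^3}{R^3},\qquad \lambda-1=\frac{(t-1)Q^3}{R^3}, \tag{5}$$
where $P,Q,R\in\mathbb C[t]$ have degree $2l$ and $t(t-1)PQR$ has no multiple root.

Let $f\colon S\to\mathbb P^1_t$ be the relatively minimal model of the surface
$$y^6=H(x,t):=x(x-1)\big(R(t)^3x-tP(t)^3\big). \tag{6}$$
A general fibre is isomorphic to the curve $y^6=x(x-1)(x-\lambda)$. This curve is totally ramified over $x=0,1,\lambda$ and has three points over $x=\infty$, so its genus is 4. Its holomorphic 1-forms have the basis
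$$\frac{dx}{y^3},\qquad\frac{dx}{y^4},\qquad\frac{dx}{y^5},\qquad\frac{x\,dx}{y^5}.$$

The action of $\mu_6$ on $y$ therefore gives a decomposition
$$f_*\omega_S=V_3\oplus V_4\oplus V_5$$
into bundles of ranks $1,1,2$. A rational section of $V_k$ has the form
$$\omega=\big(\gamma_0(t)+\gamma_1(t)x\big)\frac{dx\wedge dt}{y^k}, \tag{7}$$
where $\gamma_0,\gamma_1\in\mathbb C(t)$, and $\gamma_1=0$ unless $k=5$. We will show that only $V_3$ has global sections.

### 6.2. The surface is regular

The surface $S$ is birational to the normal cyclic cover of $\mathbb P^1\times\mathbb P^1$ obtained by adjoining $H^{1/6}$. If $\Gamma$ is the graph of $\lambda$, then
$$\operatorname{div}H=\{x=0\}+\{x=1\}+\Gamma-3\{x=\infty\}-N\{t=\infty\}. \tag{8}$$
Along $t=\infty$, the support of this divisor has normal crossings except for an ordinary triple point at $(\infty,\infty)$. Blow up that point, with exceptional curve $G$, and take the normalized cover. We check that all curves over $t=\infty$ are rational.

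- The cover is totally ramified over the strict transform of $\{t=\infty\}$, since $\gcd(N,6)=1$.
- The order of $H$ along $G$ is $1-3-N\equiv3\pmod6$. So the reduced preimage of $G$ is a cyclic triple cover of $G$. Its local exponents at the three crossings are $1,-3,-N$, which are $1,0,-1$ modulo 3. It has only two branch points, so it is rational.
- The singularities over the normal crossings are cyclic quotient singularities, which are resolved by rational curves.

Thus a smooth model of $S$ has a fibre all of whose components are rational. The Albanese map contracts this fibre. Since all fibres are numerically equivalent, it contracts every fibre and factors through $\mathbb P^1$. Hence $q(S)=0$. By (1),
$$\text{every line bundle summand of }f_*\omega_S\text{ has degree at least }-1. \tag{9}$$

### 6.3. The bundles $V_4$ and $V_5$ have no sections

Suppose that the form (7) is regular along the fibre of $S$ over $t_0$. Then it is regular over $t_0$ on every smooth birational model. We derive necessary conditions from several such models. For finite $t_0$, put $s=t-t_0$.

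**(a) Any finite $t_0$.** The surface (6) is étale over the $(x,t)$-plane at the general points of $s=0$. So $\gamma_0$ and $\gamma_1$ are regular at $t_0$.

**(b) A root of $P$.** Substitute $x=s^3x'$ and $y=sy'$. Then
$$y'^6=x'(s^3x'-1)\big(R^3x'-t(P/s)^3\big),\qquad 
\omega=s^{3-k}(\gamma_0+\gamma_1s^3x')\frac{dx'\wedge ds}{y'^k}.$$
This model is étale over the $(x',s)$-plane at the general points of $s=0$. Hence $\operatorname{ord}_{t_0}\gamma_0\ge k-3$.

**(c) A root of $Q$.** By (5), $R^3x-tP^3=R^3(x-1)-(t-1)Q^3$. The same argument with $x=1+s^3x'$ and $y=sy'$ gives $\operatorname{ord}_{t_0}(\gamma_0+\gamma_1)\ge k-3$.

**(d) A root of $R$.** Substitute $x=x'/s^3$ and $y=y'/s$. Then
$$y'^6=x'(x'-s^3)\big((R/s)^3x'-tP^3\big),\qquad 
\omega=s^{k-3}(\gamma_0+\gamma_1s^{-3}x')\frac{dx'\wedge ds}{y'^k}.$$
For $k=5$ this gives $\operatorname{ord}_{t_0}\gamma_1\ge1$.

**(e) $t_0=\infty$.** Along the curve lying over the strict transform of $\{t=\infty\}$, the orders of $t$, $y$ and $dx\wedge dt$ are $-6$, $-N$ and $-7$. The function $x$ is nonconstant on this curve. So the pole order of each $\gamma_i$ at infinity is at most $\lfloor(kN-7)/6\rfloor=kl-1$.

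Conditions (a) and (e) give inclusions
$$V_3\subset\mathcal O(3l-1),\qquad V_4\subset\mathcal O(4l-1),\qquad V_5\subset\mathcal O(5l-1)^{\oplus2}.$$
Each of $P,Q,R$ has $2l$ roots, and all these roots are distinct. So conditions (b), (c) and (d) give
$$\deg V_4\le(4l-1)-2l-2l=-1,$$
$$\deg V_5\le2(5l-1)-4l-4l-2l=-2 .$$
By (9), $V_4\cong\mathcal O(-1)$ and $V_5\cong\mathcal O(-1)^{\oplus2}$. Neither has a nonzero global section.

### 6.4. The canonical map

We now know that $H^0(K_S)=H^0(V_3)$. This is the space of $\mu_3$-invariant 2-forms, that is, the space of holomorphic 2-forms on a resolution of the double cover $w^2=H(x,t)$.

By (8), the branch curve of this double cover is
$$\{x=0\}+\{x=1\}+\{x=\infty\}+\Gamma+\{t=\infty\}.$$
It has degree 4 in $x$ and degree $N+1=6l+2$ in $t$. Its singularities are nodes, points where two smooth branches have contact of order 3, and one ordinary triple point. These are simple singularities, of types $A_1$, $A_5$ and $D_4$, so they impose no adjoint conditions. The double cover formula gives
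$$p_g(S)=h^0\big(\mathbb P^1\times\mathbb P^1,\mathcal O(0,3l-1)\big)=3l=\frac{n^2-1}{2}.$$

Thus $H^0(K_S)$ has the basis
$$t^i\,\frac{dx\wedge dt}{y^3},\qquad 0\le i\le3l-1 .$$
The canonical map of $S$ is therefore the genus 4 fibration $f$, followed by the embedding of $\mathbb P^1$ as a rational normal curve.

Since $p_g(S)\ge2$, the Kodaira dimension of $S$ is at least 1. If it were 1, the canonical map would be composed with an elliptic fibration, whereas its general fibre is irreducible of genus 4. So $S$ is of general type, and its minimal model proves Theorem B. ∎

## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.

[B] A. Beauville, *L'application canonique pour les surfaces de type général*, Invent. Math. 55 (1979), 121–140.

[BCG] H. Benammar Ammar, X. Chen, N. Grieve, *Trigonal canonically fibered surfaces*, arXiv:2506.01526.

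[BP] I. Bauer, R. Pignatelli, *Surfaces with $K^2=8$, $p_g=4$ and canonical involution*, Osaka J. Math. 46 (2009).

[C] X. Chen, *Xiao's conjecture on canonically fibered surfaces*, arXiv:1405.5236.

[CPT] C. Ciliberto, R. Pardini, F. Tovena, *Prym varieties and the canonical map of surfaces of general type*, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 29 (2000).

[D] I. Dolgachev, *Classical Algebraic Geometry: A Modern View*, Cambridge University Press, 2012.

[F] T. Fujita, *On Kähler fiber spaces over curves*, J. Math. Soc. Japan 30 (1978), 779–794.

[FM] G. Forni, C. Matheus, *An example of a Teichmüller disk in genus 4 with degenerate Kontsevich–Zorich spectrum*, preprint, 2008.

[K] I. Krichever, *Elliptic solutions of the Kadomtsev–Petviashvili equation and integrable systems of particles*, Funct. Anal. Appl. 14 (1980).

[M] M. Möller, *Shimura and Teichmüller curves*, J. Mod. Dyn. 5 (2011).

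[MP1] M. Mendes Lopes, R. Pardini, *Triple canonical surfaces of minimal degree*, Internat. J. Math. 11 (2000), 553–578.

[MP2] M. Mendes Lopes, R. Pardini, *On the degree of the canonical map of a surface of general type*, in *The Art of Doing Algebraic Geometry*, Birkhäuser, 2023; arXiv:2103.01912.

[MPP] M. Mendes Lopes, R. Pardini, R. Pignatelli, *Surfaces with canonical map of odd degree*, arXiv:2604.09216.

[P] G. P. Pirola, *On a conjecture of Xiao*, J. Reine Angew. Math. 431 (1992), 75–89.

[R] S. Recillas, *Jacobians of curves with $g^1_4$'s are the Prym's of trigonal curves*, Bol. Soc. Mat. Mexicana 19 (1974).

[TV] A. Treibich, J.-L. Verdier, *Solitons elliptiques*, in *The Grothendieck Festschrift III*, Birkhäuser, 1990.

[X1] G. Xiao, *Algebraic surfaces with high canonical degree*, Math. Ann. 274 (1986), 473–483.

[X2] G. Xiao, *Irregularity of surfaces with a linear pencil*, Duke Math. J. 55 (1987), 597–602.
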